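# The Minimax Rate of Adaptive Leaderboards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a leaderboard that holds $n$ test points and, after every adaptively chosen submission, publishes an estimate of the smallest population loss submitted so far. For $k$ submissions, Blum and Hardt placed the optimal error between the orders $(\log k/n)^{1/2}$ and $(\log(kn)/n)^{1/3}$ and asked to close the gap. Hardt later raised the exponent $1/3$ to $2/5$. We prove that the optimal exponent is $1/2$. A deterministic mechanism, running in linear time per submission, has error $O\big((\log n)^{3/2}\sqrt{\log(t\log n)/n}\big)$ in every round $t$ simultaneously. This matches the lower bound up to a polylogarithmic factor in $n$, even for exponentially many submissions. The mechanism is a cascade of sample blocks in which each block corrects the preceding one. With $L$ blocks it attains the exponent $L/(2L+1)$, so the two earlier rates are the cases $L=1,2$. The cascade also reduces the sample size of the reusable holdout.

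## I. Introduction

A benchmark evaluates many models on one test set, and each model is designed after the earlier scores have been seen. The published scores thus act as feedback from the test set to the analyst, and concentration bounds for fixed functions no longer apply. The general theory of such interactions was initiated in [3], [4]. Differential privacy answers $k$ adaptive queries with error about $k^{1/4}/\sqrt n$ [5], and on large domains no mechanism can answer much more than $n^2$ of them [6], [7].

Blum and Hardt [1] observed that a leaderboard needs less, since it only has to track the best loss so far. Their Ladder mechanism does so with error $O((\log(kn)/n)^{1/3})$, and therefore tolerates exponentially many submissions. They proved a lower bound of order $(\log k/n)^{1/2}$ and left the correct rate open. Hardt [2] added noise to the Ladder and obtained error $n^{-2/5}$, up to logarithmic factors in $k$ and $n$. This is the best previous bound that we know of. He also identified an obstacle. A leaderboard with error $\alpha$ can answer on the order of $1/\alpha$ unrestricted queries, and the bound of [5] for that task corresponds exactly to the exponent $2/5$.

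In this paper, we show that the lower bound of [1] has the correct exponent. The sample is split into blocks, and only the first block drives the public score. When two adjacent blocks disagree on a submission, both are reweighted toward agreement. A block that has influenced the lower blocks only a few times can be overfitted only slightly, so it needs even fewer corrections from the next block. The number of corrections therefore decreases geometrically along the cascade, and the last block remains accurate.

Several ingredients come from earlier work. The union bound over short descriptions of a transcript is from [1], [4]. Updating an estimate only after it fails a check, and counting the updates with a potential function, is the method of private multiplicative weights and its Euclidean variants [8], [9]; see also the guess-and-check approach of [10]. Our concentration lemma is an elementary offset inequality in the spirit of [11]. The argument here combines these through a two-sided correction rule, whose progress can be measured without knowing which of the two blocks is wrong.

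Section II defines the two settings that we study, and Section III states the results. Section IV discusses special cases, Section V contains the proofs, and Section VI concludes.

## II. Problem Definition

### A. Notation

We write $[a:b]=\{a,\dots,b\}$. The population is an unknown distribution $D$ on a measurable space $\mathcal X$, and $D(g)=\mathbb E_{X\sim D}\,g(X)$. All functions and strategies are measurable.

### B. The Setup

A mechanism holds $n$ independent points drawn from $D$. In round $t=1,2,\dots$, an analyst submits a loss function $f_t:\mathcal X\to[0,1]$. The analyst may know $D$ and the mechanism, may randomize, and is computationally unbounded. It learns about the sample only through the published values.

*1) Setting I – Leaderboard.* After round $t$ the mechanism publishes $R_t$, with error

$$\mathrm{err}_t=\Big|R_t-\min_{i\le t}D(f_i)\Big|.$$

The *minimax error* $\varepsilon^*(n,k)$ is the infimum of all $\alpha$ for which some mechanism satisfies $\Pr(\max_{t\le k}\mathrm{err}_t>\alpha)\le 1/4$ for every $\mathcal X$, every $D$ and every analyst.

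*2) Setting II – Reusable Holdout.* Together with $f_t$, the analyst submits a guess $g_t\in[0,1]$, such as a training error. The mechanism either confirms the guess and answers $A_t=g_t$, or rejects it and publishes another value $A_t$. The interaction ends after $k$ rounds or $m$ rejections. A run is *$\alpha$-valid* if every answer satisfies $|A_t-D(f_t)|\le3\alpha$ and every rejected guess satisfies $|g_t-D(f_t)|>\alpha$.

In both settings, the published values change or deviate from the guess only rarely. The next definition captures this.

**Definition 1 (Sparse interface).** An *interface* is a deterministic rule, possibly with memory, that receives in round $t$ the submission and a real number $\hat E_t$. It emits a finite, possibly empty, word $w_t$ over an alphabet of size $q\ge2$. Everything published must be a function of the submissions and the emitted words. Given positive numbers $(\tau_t)$, the interface is *$(M,H)$-sparse* if, on every input sequence,

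$$\sum_t|w_t|\le M\qquad\text{and}\qquad\sum_t\tau_t|w_t|\le H.$$

## III. Main Results

### A. Setting I – Leaderboard

**Theorem 1 (Leaderboard error).** Let $n\ge2$, $\delta\in(0,1)$ and $L=\lceil\frac12\log_2n\rceil$. There is a deterministic mechanism such that, for every $D$ and every analyst, with probability at least $1-\delta$,

$$\mathrm{err}_t\le(L+1)\sqrt{\frac{60L\ln(32Lt^2/\delta)}{n}}\qquad\text{for all }t\ge1. \tag{1}$$

The mechanism needs no bound on the number of submissions. It stores $O(n)$ numbers and evaluates each submission once at each test point. On the event in the theorem, the first $k$ rounds take $O(nk+n^{3/2})$ arithmetic operations.

The converse is due to Blum and Hardt. Appendix B proves it with the constants stated here.

**Proposition 1 (Lower bound [1]).** If $16\le k\le e^{4n}$, then $\varepsilon^*(n,k)\ge\frac18\sqrt{\ln k/n}$.

Theorem 1 with $\delta=1/4$ and Proposition 1 give the rate.

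**Corollary 1 (Minimax rate).** For $n\ge2$ and $16\le k\le e^{4n}$,

$$\frac18\sqrt{\frac{\ln k}{n}}\le\varepsilon^*(n,k)\le O\left((\ln n)^{3/2}\sqrt{\frac{\ln k+\ln\ln(3n)}{n}}\right).$$

In particular, if $k\ge16$ and $\ln k=n^{\gamma+o(1)}$ with $0\le\gamma<1$, then $\varepsilon^*(n,k)=n^{-(1-\gamma)/2+o(1)}$.

A bounded number of blocks already improves on the earlier exponents.

**Theorem 2 (Fixed number of blocks).** Let $1\le L\le n$, $\delta\in(0,1)$, $N=\lfloor n/L\rfloor$ and $B=\ln(16kL/\delta)$. There is a deterministic mechanism such that, for every $D$ and every analyst, with probability at least $1-\delta$,

$$\max_{t\le k}\mathrm{err}_t\le(L+1)\max\left\{\Big(\frac{30B}{N}\Big)^{1/2},\ \Big(\frac{15B}{N}\Big)^{\frac{L}{2L+1}}\right\}.$$

### B. Setting II – Reusable Holdout

**Theorem 3 (Holdout sample size).** Let $\alpha,\delta\in(0,1)$, $L=\max\{1,\lceil\log_2m\rceil\}$, $q=\lfloor1/\alpha\rfloor+1$ and $B=\ln(8qkL/\delta)$. If

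$$n\ge L\left\lceil30B\max\Big\{\frac{L^2}{\alpha^2},\ \frac{mL}{\alpha}\Big\}\right\rceil,$$

then there is a deterministic mechanism whose run is $\alpha$-valid with probability at least $1-\delta$, for every $D$ and every analyst.

Up to logarithmic factors, this sample size is $\alpha^{-2}+m\alpha^{-1}$, whereas Thresholdout [4] uses $\sqrt m\,\alpha^{-2}$. Theorem 3 is thus the better bound for $1\ll m\ll\alpha^{-2}$.

## IV. Examples

### A. One, Two and Three Blocks

Fix $L$ in Theorem 2 and suppose that $B\le n$.

| Blocks | Order of the error | Relation to earlier work |
|---|---|---|
| $L=1$ | $(B/n)^{1/3}$ | A version of the Ladder [1] |
| $L=2$ | $(B/n)^{2/5}$ | The exponent of [2], without added noise |
| $L=3$ | $(B/n)^{3/7}$ | Below both earlier bounds as $n\to\infty$ |

### B. Selecting the Winner

The mechanism of Theorem 1 also identifies a nearly best model. Suppose that the score has decreased by round $t$, and let $t^*\le t$ be the last round in which it did. The proof in Section V-C shows that, on the same event as (1),

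$$D(f_{t^*})\le\min_{i\le t}D(f_i)+(2L+1)\tau_t,\qquad\tau_t\le\sqrt{60L\ln(32Lt^2/\delta)/n}. \tag{2}$$

## V. Proofs

All three theorems follow from one statement, Theorem 4. Section V-A describes the cascade and states that theorem, and Section V-B proves it. Sections V-C and V-D apply it to the two settings. We use the following lemma, which is proved in Appendix A.

**Lemma 1.** Let $H\ge1$, and let $h$ be a fixed bounded function with $h\le H$. Let $P$ denote the empirical average over $N$ independent points from $D$. For every $v>0$,

$$\Pr\Big(P(h+h^2/2)-D(h)\le-\frac{2Hv}{N}\Big)\le e^{-v}.$$

### A. The Cascade

*Parameters.* Fix integers $L,N\ge1$ with $LN\le n$, and reals $r\ge2$ and $H\ge1$. Let $B_1\le B_2\le\cdots$ be indexed by the rounds, finitely or infinitely many. Assume that

$$p\triangleq q\sum_te^{-B_t}\le\frac{\delta}{8L},\qquad c\ge\frac{15rH}{N},\qquad\tau_t\triangleq\sqrt{cB_t}\le1. \tag{3}$$

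Set $\eta_t=2\tau_t/3$.

*Construction.* Take disjoint blocks $S_1,\dots,S_L$ of $N$ sample points each, and let $P_j$ be the empirical average over $S_j$. Block $j$ carries a function $h_j$, initially zero, and estimates $D(f)$ by

$$E_j(f)=P_j\big((1+h_j)f\big).$$

An implementation needs the values of $h_j$ only on $S_j$. In the analysis we regard $h_j$ as a function on all of $\mathcal X$.

For $j\in[1:L-1]$, we say that *link $j$ is violated* in round $t$ if $|E_j(f_t)-E_{j+1}(f_t)|>\tau_t$. Round $t$ proceeds as follows.

1. While some link is violated, take the smallest violated link $j$. Let $s$ be the sign of $E_j(f_t)-E_{j+1}(f_t)$, and perform the *exchange*

$$h_j\leftarrow h_j-s\eta_tf_t,\qquad h_{j+1}\leftarrow h_{j+1}+\frac{s\eta_t}{r}f_t. \tag{4}$$

2. Pass $\hat E_t=E_1(f_t)$ to the interface.

**Theorem 4 (Accuracy of the cascade).** Assume (3), and let the interface be $(r^L,H)$-sparse. For every $D$ and every analyst, with probability at least $1-\delta$,

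$$|\hat E_t-D(f_t)|\le L\tau_t\qquad\text{in every round }t.$$

On the same event, the total number of exchanges is at most the total number of emitted symbols.

### B. Proof of Theorem 4

We condition on the analyst's randomness, which is independent of the sample, and so treat the analyst as deterministic.

*Logs.* For $j\in[1:L-1]$, *log $j$* lists the pairs $(t,s)$ of all exchanges made so far on link $j$, in order. *Log 0* lists the pairs $(t,\text{symbol})$ of all symbols emitted so far. *Log $L$* is empty. For a list $a$, let $V(a)$ be the sum of $B_t$ over its entries. For log $j$ at the current moment, define

- $K_j$, its number of entries;
- $U_j$, the sum of $\tau_t$ over its entries;
- $V_j$, the sum of $B_t$ over its entries.

Finally, put $W=\sum_{j=1}^{L-1}r^jV_j$.

#### 1) The potential

Define

$$\Phi=\sum_{j=1}^Lr^jP_j(h_j+h_j^2/2),\qquad G_j(h)=P_j(h+h^2/2)-D(h).$$

**Lemma 2.** Step 1 terminates in every round. At every moment,

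$$\sum_{j=1}^Lr^jG_j(h_j)=\Phi\le-\frac c3W.$$

*Proof.* An exchange (4) leaves the function $\sum_jr^jh_j$ unchanged, so this function is identically zero. Hence $\sum_jr^jD(h_j)=0$, which gives the equality.

Consider an exchange on link $j$ in round $t$, and evaluate the estimates just before it. Then

$$\begin{aligned}
\Delta\Phi&\overset{(a)}=-r^js\eta_t\big(E_j(f_t)-E_{j+1}(f_t)\big)+\frac{r^j\eta_t^2}{2}\Big(P_j(f_t^2)+\frac{P_{j+1}(f_t^2)}{r}\Big)\\
&\overset{(b)}\le r^j\Big(-\eta_t\tau_t+\frac34\eta_t^2\Big)=-\frac{r^j\tau_t^2}{3}=-\frac c3r^jB_t,
\end{aligned}$$

where

(a) follows by expanding the two quadratic terms of $\Phi$ that change;

(b) follows because the link is violated, $0\le f_t\le1$ and $r\ge2$.

Summing over the exchanges gives the inequality. Since $x+x^2/2\ge-1/2$, the potential is bounded below, so each round contains finitely many exchanges. ∎

#### 2) Replaying the interaction

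Below, an *admissible list* for log $j$ is any finite list of entries of the type that log $j$ contains, with nondecreasing round indices.

**Lemma 3.** For each $j\in[1:L]$ and each admissible list $a$ for log $j-1$, there are functions $f_t^{j,a}:\mathcal X\to[0,1]$ with the following properties.

1. They depend on the sample only through $S_1,\dots,S_{j-1}$.
2. If log $j-1$ equals $a$ at some moment of round $t$, then $f_i=f_i^{j,a}$ for all $i\le t$.

*Proof.* For $j=1$, the list $a$ specifies the emitted words. These determine the published values and hence, inductively, the submissions. If $a$ is a list that cannot occur, define the functions arbitrarily.

For $j\ge2$, simulate the analyst, the interface and the blocks $1,\dots,j-1$. In round $i$, perform the following steps.

- Run Step 1 on the links $1,\dots,j-2$ only.
- For each entry $(i,s)$ of $a$, in order, subtract $s\eta_if_i$ from $h_{j-1}$, and run Step 1 on the links $1,\dots,j-2$ again.
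- Pass $E_1(f_i)$ to the interface.

Each of these loops terminates by the argument in Lemma 2. Let $f_i^{j,a}$ be the simulated submissions. The simulation reads only $S_1,\dots,S_{j-1}$, which proves the first property.

In the real run, exchanges on links $j,j+1,\dots$ do not alter $h_1,\dots,h_{j-1}$. An exchange on link $j-1$ occurs only when no smaller link is violated. The real and simulated runs therefore perform the same operations on $h_1,\dots,h_{j-1}$ in all rounds before $t$. They publish the same values in those rounds, and so produce the same $f_1,\dots,f_t$. ∎

For admissible lists $a$ and $b$ for logs $j-1$ and $j$, define

$$h^{j,a,b}=\frac{\mathbb 1\{j\ge2\}}{r}\sum_{(t,s)\in a}s\eta_tf_t^{j,a}-\sum_{(t,s)\in b}s\eta_tf_t^{j,a},$$

where the first sum is omitted for $j=1$. By (4) and Lemma 3, at every moment $h_j=h^{j,a,b}$ for the current logs $a$ and $b$. For fixed $a$ and $b$, the function $h^{j,a,b}$ is independent of $S_j$.

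#### 3) The error events

Each entry of a list consists of a round and one of at most $q$ symbols. Therefore, for each log,

$$\sum_ae^{-V(a)}\le\sum_{K\ge0}p^K=\frac1{1-p}. \tag{5}$$

Let $\mathcal E_1$ be the event that, for some $j$ and some lists $a,b$ that are not both empty, we have $h^{j,a,b}\le H$ and

$$G_j(h^{j,a,b})\le-\frac{2H}{N}\big(V(a)+V(b)\big).$$

Condition on $S_1,\dots,S_{j-1}$ and apply Lemma 1 to each pair $(a,b)$. By (5) and $p\le\delta/(8L)\le1/8$,

$$\Pr(\mathcal E_1)\le L\big((1-p)^{-2}-1\big)\le3Lp\le\frac{3\delta}{8}.$$

Let $\mathcal E_2$ be the event that, for some list $a$ and some round $t$,

$$\big|P_L(f_t^{L,a})-D(f_t^{L,a})\big|>\sqrt{\frac{V(a)+B_t}{2N}}.$$

Condition on $S_1,\dots,S_{L-1}$ and apply Hoeffding's inequality [12]. This gives

$$\Pr(\mathcal E_2)\le\sum_{a,t}2e^{-V(a)-B_t}\le\frac{2p/q}{1-p}\le\frac\delta7.$$

Thus $\Pr(\mathcal E_1\cup\mathcal E_2)\le\delta$. For the rest of the proof, assume that neither event occurs.

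#### 4) The logs shrink geometrically

**Lemma 4.** At every moment,

$$W\le V_0,\qquad\sum_{j=1}^{L-1}r^jU_j\le U_0,\qquad\sum_{j=1}^{L-1}r^jK_j\le K_0. \tag{6}$$

*Proof.* We first show that if $W\le V_0$ has held up to the present moment, then the other two inequalities hold now. Let $x_i$ be the total weight $r^j$ of the exchanges made so far in round $i$, minus the number of symbols emitted so far in that round. By assumption, every partial sum of the sequence $(x_iB_i)$ is nonpositive. Summation by parts then gives $\sum_ix_iB_i\omega_i\le0$ for every positive nonincreasing sequence $(\omega_i)$. The choices $\omega_i=\tau_i/B_i=\sqrt{c/B_i}$ and $\omega_i=1/B_i$ yield the two inequalities.

We now prove $W\le V_0$ by induction over the operations. It holds initially, and emitting a symbol only increases $V_0$. Consider an exchange in round $t$, and assume that (6) holds up to it.

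Just before the exchange, $U_j\le Hr^{-j}$ for $j\ge1$, because the interface is sparse. Consequently,

$$\sup|h_1|\le\frac23U_1\le\frac H3,\qquad\sup|h_j|\le\frac23\Big(U_j+\frac{U_{j-1}}r\Big)\le\frac{4H}{3r^j}\le\frac H3\quad(j\ge2).$$

The exchange changes each function by at most $\eta_t\le2/3$. Hence $h_j\le H$ for all $j$ just after it.

Since $\mathcal E_1$ does not occur, just after the exchange we have

$$G_j(h_j)\ge-\frac{2H}{N}(V_{j-1}+V_j)\qquad\text{for every }j. \tag{7}$$

If logs $j-1$ and $j$ are both empty, then $h_j=0$ and (7) holds trivially. It follows that

$$-\frac{5rH}{N}W\overset{(a)}\ge\sum_{j=1}^Lr^jG_j(h_j)\overset{(b)}\ge-\frac{2H}{N}\big(rV_0+(1+r)W\big),$$

where

(a) follows from Lemma 2 and $c\ge15rH/N$;

(b) follows by summing (7) with the weights $r^j$ and using $V_L=0$.

Rearranging gives $(3r-2)W\le2rV_0$. Since $r\ge2$, we obtain $W\le V_0$. ∎

The last inequality in (6) proves the claim about the number of exchanges.

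#### 5) Accuracy

Consider the end of Step 1 in round $t$. By (6) and sparsity,

$$K_{L-1}\le K_0r^{-(L-1)}\le r.$$

This also holds for $L=1$, where it reads $K_0\le r$. Hence $V_{L-1}\le rB_t$ and $\sup|h_L|\le\eta_t$. Therefore,

$$\begin{aligned}
|\hat E_t-D(f_t)|&\le|E_1(f_t)-E_L(f_t)|+|E_L(f_t)-P_L(f_t)|+|P_L(f_t)-D(f_t)|\\
&\overset{(a)}\le(L-1)\tau_t+\frac23\tau_t+\sqrt{\frac{(r+1)B_t}{2N}}\\
&\overset{(b)}\le L\tau_t,
\end{aligned}$$

where

(a) follows because no link is violated, $\sup|h_L|\le\eta_t$, and $\mathcal E_2$ does not occur (using Lemma 3 with $j=L$);

(b) follows from $r+1\le3r/2$ and $\tau_t^2\ge15rB_t/N$, which bound the square root by $\tau_t/\sqrt{20}<\tau_t/3$.

This proves Theorem 4. ∎

### C. Proofs of Theorems 1 and 2

*The interface.* Take $q=2$ and $H=1$, and start with $R=1$. In round $t$, as long as $R-\tau_t\ge\max\{\hat E_t,0\}$, replace $R$ by $R-\tau_t$ and emit one fixed symbol. Then publish $R_t=R$.

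The score is a function of the emitted words and stays in $[0,1]$. Hence $\sum_t\tau_t|w_t|\le1$ and $\sum_t|w_t|\le1/\tau_1$. The interface is therefore $(r^L,1)$-sparse whenever $r^L\ge1/\tau_1$.

We run the cascade only in the rounds with $\tau_t\le1$, which form an initial segment. Afterwards the score is frozen, and the bound $\mathrm{err}_t\le(L+1)\tau_t$ is trivial.

*The error.* Let $\mu_t$ be the minimum over $i\le t$ of $\hat E_i$ clipped to $[0,1]$. Every decrease in round $i$ leaves $R\ge\max\{\hat E_i,0\}$. At the end of round $i$ we have $R_i<\max\{\hat E_i,0\}+\tau_i$ and $R_i\le1$. Since $(\tau_i)$ is nondecreasing and $(R_i)$ is nonincreasing,

$$\mu_t\le R_t\le\mu_t+\tau_t.$$

Clipping does not increase the distance to $D(f_i)\in[0,1]$. On the event of Theorem 4, we thus have $|\mu_t-\min_{i\le t}D(f_i)|\le L\tau_t$, and so

$$\mathrm{err}_t\le(L+1)\tau_t. \tag{8}$$

Moreover, if $t^*$ is the last round in which the score decreased, then $D(f_{t^*})\le\hat E_{t^*}+L\tau_t\le R_t+L\tau_t$. Together with (8), this gives the first inequality in (2).

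*Proof of Theorem 1.* Choose

$$N=\lfloor n/L\rfloor,\qquad r=2,\qquad c=30/N,\qquad B_t=\ln(32Lt^2/\delta).$$

Then $p\le\frac{\delta}{16L}\cdot\frac{\pi^2}{6}\le\frac{\delta}{8L}$, so (3) holds. Also $\tau_1\ge n^{-1/2}\ge2^{-L}$, so the interface is sparse. Since $N\ge n/(2L)$, we have $\tau_t\le\sqrt{60LB_t/n}$, and (8) gives (1).

On the same event there are at most $1/\tau_1\le\sqrt n$ exchanges in total. Each exchange, and each round apart from its exchanges and emitted symbols, costs $O(n)$ operations. This gives the stated running time. ∎

*Proof of Theorem 2.* For $t\le k$, choose

$$B_t=B,\qquad r=\max\Big\{2,\ \Big(\frac{N}{15B}\Big)^{\frac1{2L+1}}\Big\},\qquad c=\frac{15r}{N}.$$

Then $p=\delta/(8L)$. The common value $\tau$ of the tolerances satisfies $\tau^2=15rB/N$, so $r^{2L+1}\ge N/(15B)$ implies $r^L\ge1/\tau$. Finally, $\tau$ equals the maximum in the statement, and (8) completes the proof. ∎

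### D. Proof of Theorem 3

Choose

$$r=2,\qquad\tau=\alpha/L,\qquad H=\max\{1,m\tau\},\qquad B_t=B,\qquad c=\tau^2/B,\qquad N=\lfloor n/L\rfloor.$$

The assumption on $n$ gives $N\ge30HB/\tau^2$, so (3) holds.

The interface confirms the guess and emits nothing if $|g_t-\hat E_t|\le2\alpha$. Otherwise, it rejects the guess and emits one symbol. This symbol names the point of $\{0,\alpha,2\alpha,\dots\}\cap[0,1]$ nearest to $\hat E_t$ clipped to $[0,1]$, and that point is published. The grid has $q$ points. The interface stops after $m\le2^L$ symbols, so it is $(2^L,H)$-sparse.

By Theorem 4, with probability at least $1-\delta$ we have $|\hat E_t-D(f_t)|\le\alpha$ in every round. On this event, a confirmed guess is within $3\alpha$ of $D(f_t)$, and a published grid point is within $2\alpha$ of it. A rejected guess is more than $\alpha$ away from it. The run is therefore $\alpha$-valid. ∎

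## VI. Conclusions and Further Work

The minimax leaderboard error is $\sqrt{\log k/n}$ up to a polylogarithmic factor in $n$. This determines the exponent left open in [1], [2], and one deterministic mechanism attains it in all rounds at once.

We have not determined the logarithmic factor. In Theorem 1, a factor $\sqrt L$ comes from splitting the sample, and a factor $L$ comes from adding the tolerances of the links. We do not know whether either is necessary. The constants have not been optimized, and as stated the bounds are informative only for large test sets.

## Appendix A: Proof of Lemma 1

Let $\lambda=1/(2H)\le1/2$. For $y\le1/2$ we have $\ln(1-y)\ge-y-y^2$. Taking $y=\lambda x$ with $x\le H$, and using $\lambda^2\le\lambda/2$, gives

$$e^{-\lambda(x+x^2/2)}\le1-\lambda x.$$

Consequently, for $X\sim D$,

$$\mathbb E\,e^{-\lambda(h(X)+h(X)^2/2-D(h))}\le(1-\lambda D(h))\,e^{\lambda D(h)}\le1.$$

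By independence, $\exp\big(-\lambda N[P(h+h^2/2)-D(h)]\big)$ has expectation at most $1$. On the event in the lemma, this variable is at least $e^v$. Markov's inequality gives the result. ∎

## Appendix B: Proof of Proposition 1

The argument follows [1]. Let $\mathcal X=\{0,1\}^k$, $f_t(x)=x_t$ and $\epsilon=\frac14\sqrt{\ln k/n}\le\frac12$. Draw $J$ uniformly from $[1:k]$. Under $D_J$, the coordinates are independent, coordinate $J$ has mean $1/2-\epsilon$, and every other coordinate has mean $1/2$.

If $\max_{t\le k}\mathrm{err}_t<\epsilon/2$, then $J$ is the first round in which $R_t<1/2-\epsilon/2$. On the other hand, the divergence of $D_J$ from the uniform distribution is at most $4\epsilon^2$. The mutual information between $J$ and the sample is therefore at most $4n\epsilon^2=\frac14\ln k$.

By Fano's inequality [13], every estimate of $J$ fails with probability at least $1-\frac14-\frac{\ln2}{\ln k}\ge\frac12$. Hence, for some value of $J$, the error is at least $\epsilon/2$ with probability at least $1/2$. ∎
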